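\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\et}{\mathrm{et}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\lra}{\longrightarrow}
\newcommand{\bX}{\mathbf X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
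\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fZ}{\mathfrak Z}

\begin{document}
\title{Monodromy groups of isocrystals on liftable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a connected projective smooth variety over an algebraically
closed field of characteristic $p>0$, with a projective lift to the Witt
vectors. We prove that every semisimple group, connected or not, which is
the monodromy group of an isocrystal on $X$ is also the monodromy group of
an $\ell$-adic local system on $X$ with the same Betti numbers, for each
$\ell\neq p$. We assume no Frobenius structure, no stability condition and
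no bound on $p$ or on the rank. Over a finite field, we find a convergent
$F$-isocrystal with the same invariants. The main tool is a fixed point
theorem for polarized self-maps of rigid analytic spaces.
\end{abstract}

\tableofcontents

\section*{Introduction}

The theorem of Malcev \cite{Ma} and Grothendieck \cite{Gr} says that a
connected projective smooth complex variety with trivial etale fundamental
group carries no non-trivial integrable connection. Its proof gives more. A
Zariski dense representation of a finitely generated group in a semisimple
group $G$ can be specialized to one which is $\ell$-adically integral for
large $\ell$. So the etale fundamental group sees every semisimple group
which is the monodromy group of a connection.

In characteristic $p>0$, the analogue of the first statement for stratified
bundles is Gieseker's conjecture, proved by Esnault and Mehta \cite{EM}.
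Esnault and Sun \cite{ESu} went on to treat abelian fundamental groups. For
isocrystals, the analogue is a conjecture of de Jong. Shiho \cite{Sh} studied
it on varieties liftable to characteristic zero, and proved it for convergent
isocrystals whose lattices satisfy (semi)stability conditions. Further cases
are due to Esnault and Shiho \cite{ES1}, \cite{ES2}. The analogue of the
stronger statement is the following question, which has content for every
variety and not only for simply connected ones.

\begin{ques}\label{ques}
Let $X$ be a connected projective smooth variety over an algebraically closed
field $k$ of characteristic $p>0$. If a semisimple group $G$, possibly
disconnected, is the monodromy group of an isocrystal on $X$, does
$\pi_1^{\et}(X)$ have a Zariski dense $\ell$-adic representation in $G$?
\end{ques}

For $F$-isocrystals defined over a finite field, the answer is yes by the
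theory of companions \cite{Ab}, \cite{AE}, \cite{Ke}, \cite{Dr2}. But the
semisimple ones among these are countable in number, while isocrystals move in
analytic families. Esnault and Groechenig \cite{EG} construct Frobenius
structures on rigid connections for almost all $p$. Following a proposal of
Deligne \cite{De}, Abe and Yu \cite{AY} recently realized Frobenius pullback as
a self-map of a moduli space of isocrystals on a liftable variety, and
expressed the number of its periodic points as a Lefschetz number.

We answer Question \ref{ques} affirmatively when $X$ has a projective lift to
$W(k)$, or more generally to a discrete valuation ring of absolute
ramification index at most $p-1$ (Theorem \ref{thm:2}). The local system can be
chosen with the same Betti numbers as the isocrystal. Over a finite field we
prove that there is a convergent $F$-isocrystal with the same monodromy group
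and Betti numbers, and that there are infinitely many if the given isocrystal
has no Frobenius structure (Theorem \ref{thm:1}). As a corollary, if
$\pi_1^{\et}(X)$ is virtually solvable, so is the monodromy group of every
isocrystal. The case of trivial $\pi_1^{\et}(X)$ removes the (semi)stability
conditions of \cite{Sh} for such lifts.

These results do not reduce to the theorem in characteristic zero. That theorem
gives a representation of the fundamental group of the generic fiber, and
there is no reason for it to factor through the quotient $\pi_1^{\et}(X)$. We do
use the lift in an essential way. We prove nothing for non-liftable varieties
or for more ramified lifts, which are allowed in \cite{Sh}, and we do not prove
that $F$-isocrystals are Zariski dense in the moduli space.

The proof goes as follows. First we show that a polarized self-map of a rigid
space $Z$ with relatively compact image has a periodic point outside any
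closed subspace on which certain classes of top coherent cohomology vanish. For
this we construct a compact operator with eigenvalue $1$, and show that the
traces of its powers are supported at periodic points. Next we prove that
Frobenius pullback is polarized on the moduli space of isocrystals. Finally we
consider the locus where the monodromy group and the Betti numbers are at least
as special as the given ones. Hyperk\"ahler geometry shows that a component of
dimension $d$ has coherent cohomology in a degree $\geq d/2$, and that the
relevant classes vanish on each smaller locus of the same kind.

The use of periodic points in moduli spaces comes from Drinfeld \cite{Dr1} and
Esnault--Mehta \cite{EM}. For polarized endomorphisms of projective varieties,
density of periodic points is due to Fakhruddin \cite{Fa}. Both \cite{EM} and
\cite{Fa} rest on a theorem of Hrushovski, which does not apply to our analytic
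maps. Our trace argument is in the spirit of the Woods Hole formula and of
Anderson's trace formula \cite{An}.

\section{Preliminaries and statement of results}

Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$,
with uniformizer $\varpi$, fraction field $K$ and residue field $k$. The field
$k$ will be finite or algebraically closed. We assume throughout that
\[
\text{the absolute ramification index $e$ of $V$ is at most $p-1$.}
\]
This holds for $V=W(k)$ and every $p$. Let $\fX$ be a projective smooth
$V$-scheme with geometrically connected fibers of positive dimension. We write
$X$ for its special fiber and $\bX$ for its generic fiber.

By an \emph{isocrystal} on $X$ we mean a vector bundle $E$ with integrable
connection on $\bX_{\ol K}$ with the following property: over the ring of
integers $V'$ of some finite extension of $K$, it has a coherent lattice on
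$\fX_{V'}$, stable under the connection, whose reduction has nilpotent
$p$-curvature. These are the objects of the isogeny category of coherent
crystals on $X/V$, with coefficients extended to $\ol K$. They include the
convergent isocrystals \cite[Proposition 1.1]{Sh}.

Isocrystals are stable under tensor operations and under subquotients of
connections. So the \emph{monodromy group} of an isocrystal $E$ of rank $r$,
the Tannaka dual of the category it generates, is that of the connection. It is
a subgroup of $\GL_r$ over $\ol K$, well defined up to conjugacy. We call an
algebraic group \emph{semisimple} if its identity component is semisimple,
possibly trivial. A semisimple subgroup of $\GL_r$ is conjugate to one defined
over $\ol\Q$, and we regard it as a group over $\ol\Q$. We put
$\beta^i(E):=\dim H^i_{\dR}(\bX_{\ol K},E)$.

Suppose that $k$ is finite with $q$ elements. The $q$-th power Frobenius $F$ of
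$X$ induces a $\ol K$-linear tensor functor $F^*$ on isocrystals. We call $E$
\emph{periodic} if $F^{n*}E\cong E$ for some $n\geq1$. A periodic isocrystal is
convergent \cite[2.4.2]{Be1}, so it underlies a convergent $F$-isocrystal over
a finite extension of $k$.

\begin{lem}\label{lem:frob}
Let $k$ be finite. The functor $F^*$ is fully faithful, and its essential image
is stable under subobjects. It preserves monodromy groups and the numbers
$\beta^i$.
\end{lem}

\begin{proof}
Write $q=p^m$. By Frobenius descent (\cite[2.3.7]{Be2}, recalled in
\cite[\S1]{Sh}), $F^*$ is an equivalence from $\cO$-coherent quasi-nilpotent
$D$-modules of level $0$ to those of level $m$. A differential operator of
level $m$ and finite order becomes of level $0$ when multiplied by a power of
$p$. Hence, for $p$-torsion free modules of level $m$, horizontal maps are
linear for the operators of level $m$, and saturated horizontal submodules are
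stable under them. This proves the first sentence, and the assertion on
monodromy groups follows.

That pullback on cohomology is bijective can be checked locally. Take
invertible coordinates $t_i$ and the lift $t_i\mapsto t_i^q$ of $F$, and put
$\nabla_i=\nabla(t_i\partial_i)$. The de Rham complex of $F^*E$ is the direct
sum, over multi-indices $\alpha$ with $0\leq\alpha_i<q$, of the Koszul complexes
of the operators $\alpha_i+q\nabla_i$ on $E$. Pullback identifies the de Rham
complex of $E$ with the summand $\alpha=0$. If $\alpha_i\neq0$, then
$\alpha_i+q\nabla_i$ is invertible, since $\nabla_i$ preserves a lattice and
$|q|<|\alpha_i|$. So the other summands are acyclic.
\end{proof}

Our results are the following two theorems.

\begin{thm}\label{thm:1}
Let $k$ be finite, and let $E$ be an isocrystal on $X$ whose monodromy group
$G\subseteq\GL_r$ is semisimple. Then there is a periodic isocrystal $E'$ on $X$
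with monodromy group $G\subseteq\GL_r$ and with $\beta^i(E')=\beta^i(E)$ for all
$i$. If $E$ is not periodic, there are infinitely many non-isomorphic such $E'$.
\end{thm}

\begin{thm}\label{thm:2}
Let $k$ be algebraically closed, and let $E$ be an isocrystal on $X$ whose
monodromy group $G\subseteq\GL_r$ is semisimple. For every prime $\ell\neq p$
and every embedding $\ol\Q\to\ol\Q_\ell$, there is a continuous homomorphism
\[
\pi_1^{\et}(X)\lra G(\ol\Q_\ell)
\]
with Zariski dense image, such that the associated local system $\mathbb L$ of
rank $r$ satisfies $\dim H^i_{\et}(X,\mathbb L)=\beta^i(E)$ for all $i$.
\end{thm}

For arbitrary monodromy groups we obtain the following.

\begin{cor}\label{cor:1}
Let $k$ be algebraically closed, and let $G$ be the monodromy group of an
isocrystal on $X$. Let $\ol G$ be the quotient of $G$ by its connected solvable
radical.
\begin{enumerate}
\item[{\rm(1)}] For each $\ell\neq p$, the group $\pi_1^{\et}(X)$ has a continuous
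Zariski dense representation in $\ol G(\ol\Q_\ell)$.
\item[{\rm(2)}] If $\pi_1^{\et}(X)$ has no non-abelian free subgroup, for
instance if it is virtually solvable, then $G$ is virtually solvable.
\item[{\rm(3)}] If $\pi_1^{\et}(X)$ is trivial, so is $G$.
\end{enumerate}
\end{cor}

\begin{proof}
A faithful representation of $\ol G$ defines an isocrystal with monodromy group
$\ol G$, so Theorem \ref{thm:2} gives (1). If $\ol G$ is infinite, a Zariski dense
subgroup of it contains a non-abelian free group by the Tits alternative, and
this free group lifts to $\pi_1^{\et}(X)$. This gives (2). In (3), $G$ is connected
and solvable by (1). Descend $\bX$ and the connection to a finitely generated
field and embed it in $\C$. Then $G$ is the Zariski closure of the image of a
topological fundamental group whose abelianization is finite, because
$H^1_{\et}(X,\Q_\ell)=0$. So $G$ has finite abelianization, and hence is trivial.
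\end{proof}

Over a finite field the comparison works in both directions.

\begin{cor}\label{cor:2}
Let $k$ be finite, let $\ell\neq p$, and let $G\subseteq\GL_r$ be semisimple. The
following are equivalent.
\begin{enumerate}
\item[{\rm(a)}] $G$ is the monodromy group of an isocrystal on $X$.
\item[{\rm(b)}] $G$ is the monodromy group of a periodic isocrystal on $X$.
\item[{\rm(c)}] $G$ is the geometric monodromy group of a lisse
$\ol\Q_\ell$-sheaf on $X\otimes_kk'$, for some finite extension $k'$ of $k$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{thm:1} gives the equivalence of (a) and (b). That of (b) and (c) is
the theory of companions, recalled in Lemma \ref{lem:comp} below.
\end{proof}

\section{Proofs}

We begin with the fixed point theorem, which is independent of isocrystals.
Topological statements on rigid spaces refer to the associated Berkovich spaces.

Let $K'$ be a finite extension of $\Q_p$, with ring of integers $V'$, uniformizer
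$\pi$ and residue field $k'$. Let $\fZ$ be a non-empty flat formal $V'$-scheme of
finite type, with generic fiber $Z$. We assume that its special fiber $Z_0$ is
projective over an affine space over $k'$. Let $\cL$ be a line bundle on $\fZ$
which is ample on $Z_0$, and let $L$ be its generic fiber. We say that a line
bundle on $Z$ \emph{has degree $m$} if it extends to a line bundle on $\fZ$ which
is isomorphic to $\cL^m$ on $Z_0$. Serre vanishing on $Z_0$, applied to a flat
model of a coherent sheaf $\cG$ on $Z$, gives an integer $m(\cG)$ with
\begin{equation}\label{eq:van}
H^i(Z,\cG\otimes N)=0\quad\text{for all $i>0$ and all $N$ of degree $\geq m(\cG)$.}
\end{equation}
Let $\cd(Z)$ be the largest $j$ such that $H^j(Z,\cG)\neq0$ for some coherent $\cG$.

Fix sections $f_0,\dots,f_s$ of $L$ which define a monomorphism $Z\to\PP^s$. For
$a\geq1$ and $j\geq0$, let $P_{a,j}$ be the pullback of $\Omega^j_{\PP^s}$ by
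$(f_0^a:\dots:f_s^a)$. The truncated Koszul complex
\begin{equation}\label{eq:kos}
0\to P_{a,j}\to\textstyle\bigwedge^j(L^{-a})^{\oplus(s+1)}\to\cdots\to
(L^{-a})^{\oplus(s+1)}\to\cO_Z\to0
\end{equation}
defines a class $v_{a,j}\in H^j(Z,P_{a,j})$. For $j=0$ this is the section $1$.

\begin{prop}\label{prop:fix}
Let $\Phi:Z\to Z$ be a morphism satisfying the following conditions.
\begin{enumerate}
\item[{\rm(A)}] $\Phi(Z)$ is covered by finitely many affinoid opens $U'_i$, each
relatively compact in an affinoid open $U_i$ of $Z$.
\item[{\rm(B)}] There is $q\geq2$ such that $\Phi^{n*}L$ has degree $q^n$ for all
$n\geq1$.
\item[{\rm(C)}] The fixed subspace of $\Phi^n$ is reduced for all $n\geq1$.
\end{enumerate}
Put $j=\cd(Z)$. Let $Y\subseteq Z$ be a closed subspace such that
$v_{a,j}|_Y=0$ for all $a$. Then $\Phi$ has a periodic classical point outside $Y$.
\end{prop}

\begin{proof}
Let $I$ be the ideal of $Y$. Put $N_n=\Phi^{n*}L\otimes L^{-1}$, which has degree
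$q^n-1$.

First we construct an operator with a fixed vector. By \eqref{eq:kos} and
dimension shifting, the map
\begin{equation}\label{eq:gen}
\Hom(P_{a,j},\cG)\lra H^j(Z,\cG),\qquad u\longmapsto u(v_{a,j}),
\end{equation}
is surjective if $\cG\otimes L^{ia}$ has no higher cohomology for $1\leq i\leq j$.
So $v_{a,j}\neq0$ for large $a$. Fix such an $a$, and write $P$, $v$ for $P_{a,j}$,
$v_{a,j}$. Choose a surjection $\alpha:(L^{-b})^{\oplus t}\to P$ with $b\geq1$. Since
$v|_Y=0$, the class $v$ comes from $H^j(Z,I\otimes P)$. Since $H^{j+1}$ vanishes on
coherent sheaves, $v$ even comes from a class
$\tilde w\in H^j(Z,I\otimes L^{-b})^{\oplus t}$. Let $w$ be the image of $\tilde w$ in
$H^j(Z,L^{-b})^{\oplus t}$. Then $\alpha(w)=v$, so $w\neq0$.

Now apply \eqref{eq:gen} to the pullback of \eqref{eq:kos} by $\Phi^n$. By (B) and
\eqref{eq:van}, for large $n$ there is
$u:\Phi^{n*}P\to(I\otimes L^{-b})^{\oplus t}$ with $u(\Phi^{n*}v)=\tilde w$. The
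composite $\sigma=u\circ\Phi^{n*}\alpha$ is a square matrix with entries in
$H^0(Z,I\otimes N_n^b)$. The endomorphism $\Theta=\sigma\circ\Phi^{n*}$ of
$H^j(Z,L^{-b})^{\oplus t}$ satisfies
\begin{equation}\label{eq:eigen}
\Theta(w)=w.
\end{equation}

Next we take traces, using the theory of compact operators in \cite{Se}. For a
vector bundle $\cG$, the alternating \v Cech complex $C^\bullet(\mathfrak U,\cG)$ of a
finite affinoid cover $\mathfrak U$ is a bounded complex of Banach spaces. Let
$\ol H(\cG)$ be the quotient of $H^j(Z,\cG)$ by the closure of zero. Closed
subspaces of Banach spaces over $K'$ have closed complements, so refinement maps
are homotopy equivalences of Banach complexes. In particular the Banach space
$\ol H(\cG)$ does not depend on $\mathfrak U$.

Let $\mathfrak U$ contain the $U_i$ of (A). Let $\mathfrak U'$ be a finite affinoid cover
refining $\mathfrak U$ and $\{\Phi^{-1}U'_i\}$. The pullback
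$C^\bullet(\mathfrak U,\cG)\to C^\bullet(\mathfrak U',\Phi^*\cG)$ factors through restrictions from
intersections of the $U_i$ to intersections of the $U'_i$, so it is compact.
Composing with a homotopy inverse of the refinement map, we represent $\Phi^*$ by
a compact chain map $C^\bullet(\mathfrak U,\cG)\to C^\bullet(\mathfrak U,\Phi^*\cG)$.

Thus $\Theta$ is induced by a compact endomorphism of the \v Cech complex. By Riesz
theory this complex is the topological direct sum of a finite dimensional stable
subcomplex and a stable subcomplex on which $1-\Theta$ is invertible. By
\eqref{eq:eigen}, $w$ lies in the cohomology of the first summand, so its image in
$\ol H(L^{-b})^{\oplus t}$ is non-zero. Hence $\Theta$ is a compact operator on this
Banach space with eigenvalue $1$. The Fredholm determinant of each power of
$\Theta$ is therefore non-constant. As $K'$ has characteristic zero, the trace of
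$\Theta^l$ is non-zero for infinitely many $l$.

For $m,c\geq1$ and $g\in H^0(Z,N_m^c)$, let $\tau_{m,c}(g)$ be the trace of the compact
operator $g\circ\Phi^{m*}$ on $\ol H(L^{-c})$. The matrix entries of $\Theta^l$ are operators
of this form, with $m=ln$, $c=b$ and $g\in H^0(Z,I\otimes N_m^b)$. So, for arbitrarily
large $m$, the linear form $\tau_{m,b}$ is non-zero on $H^0(Z,I\otimes N_m^b)$. By
\eqref{eq:van} we can fix such an $m$ for which the map
\begin{equation}\label{eq:surj}
H^0(Z,I\otimes N_m^c\otimes L^{-1})^{\oplus(s+1)}\lra H^0(Z,I\otimes N_m^c)
\end{equation}
given by the $f_i$ is surjective for every $c\geq1$.

Let $g\in H^0(Z,N_m^c\otimes L^{-1})$ and $f\in H^0(Z,L)$. The two composites of
$g\circ\Phi^{m*}:\ol H(L^{-c})\to\ol H(L^{-c-1})$ and $f:\ol H(L^{-c-1})\to\ol H(L^{-c})$ have
the same trace. In other words,
\begin{equation}\label{eq:comm}
\tau_{m,c}(gf)=\tau_{m,c+1}(g\,\Phi^{m*}f).
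\end{equation}
By \eqref{eq:surj}, \eqref{eq:comm} and induction, $\tau_{m,c}$ is non-zero on
$H^0(Z,I\otimes N_m^c)$ for every $c\geq b$.

On the other hand, the ideal $J$ of the fixed subspace of $\Phi^m$ is generated by
the minors $\delta_{il}=f_i\,\Phi^{m*}f_l-f_l\,\Phi^{m*}f_i$. By \eqref{eq:van}, for large $c$
every element of $H^0(Z,J\otimes N_m^c)$ is a sum of sections $g\delta_{il}$ with $g$ a
global section. By \eqref{eq:comm},
\[
\tau_{m,c}(g f_i\,\Phi^{m*}f_l)=\tau_{m,c+1}(g\,\Phi^{m*}f_i\,\Phi^{m*}f_l)
\]
is symmetric in $i$ and $l$. So $\tau_{m,c}$ vanishes on $H^0(Z,J\otimes N_m^c)$ for large
$c$. Hence $I\not\subseteq J$. Since $J$ is radical by (C), some classical fixed point
of $\Phi^m$ lies outside $Y$.
\end{proof}

To apply the proposition we need a lower bound for $\cd(Z)$.

\begin{lem}\label{lem:cd}
Assume that $Z$ has pure dimension $d$, and that there is a projective morphism
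from $Z_0$ to an affine space whose image has dimension $\epsilon$. Then
$\cd(Z)\geq d-\epsilon$.
\end{lem}

\begin{proof}
By Noether normalization there is a projective surjection
$g=(g_i):Z_0\to\A^\epsilon_{k'}$. As $Z_0$ has pure dimension $d$, the generic fiber of $g$
has dimension $m=d-\epsilon$. Let $n^i$ be the dimension of the $i$-th cohomology of
$\cL^{-b}$ on this fiber. By duality, $n^m$ grows like $b^m$, while
$n^{m-1}=O(b^{m-1})$. Fix $b$ with $n^m>n^{m-1}$.

Suppose that $\cd(Z)<m$. By the open mapping theorem, $H^m(\fZ,\cL^{-b})$ and
$H^{m+1}(\fZ,\cL^{-b})$ are killed by some $\pi^c$. Then $\pi^{2c}$ kills
$H^m(\fZ,\cL^{-b}/\pi^n)$ for all $n$.

Fix $n$. For large $t$ the functions $g_i^{p^t}$ lift to $\fZ\otimes V'/\pi^n$, and define a
proper morphism to $\A^\epsilon_{V'}$. For $i\leq n$, let $\lambda_i$ be the length of
$H^m(\fZ,\cL^{-b}/\pi^i)$ at the generic point of $\A^\epsilon_{k'}$. At this point $H^m$ is
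right exact. So $\lambda_n\leq2c\lambda_1=2c\,p^{t\epsilon}n^m$. The exact sequences
\[
0\to\cL^{-b}/\pi^{i-1}\to\cL^{-b}/\pi^i\to\cL^{-b}/\pi\to0
\]
give $\lambda_i\geq\lambda_{i-1}+p^{t\epsilon}(n^m-n^{m-1})$. Therefore
$n(n^m-n^{m-1})\leq2c\,n^m$, which is false for large $n$.
\end{proof}

From now on, until the end of the proof of Theorem \ref{thm:1}, the field $k$ is
finite with $q$ elements. We fix an isomorphism $\ol K\cong\C$ and a rank $r$. Let
$\fC$ be a projective smooth curve over $V$ with geometrically connected special
fiber $C$. We recall the moduli spaces we need from \cite{Si2}, \cite{Si3},
\cite{La1}, \cite{La2}.

Let $\cH$ be the moduli space of semistable $\lambda$-connections of rank $r$ and
degree $0$ on $\fC$. It is quasi-projective over $V$, and it has a $\Gm$-action for
which $\lambda:\cH\to\A^1_V$ has weight one. Its fiber $M$ at $\lambda=1$ is the moduli
space of semistable connections. There are two proper equivariant Hitchin
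morphisms, whose coordinates have positive weights:
\[
h_0:\cH|_{\lambda=0}\lra\A^\nu_V,\qquad
(\lambda,h):\cH\otimes k\lra\A^1_k\times\A^\nu_k .
\]
The first is the characteristic polynomial of the Higgs field, and $h$ is that of
the $p$-curvature. (Formation of $\cH$ commutes with base change only up to finite
universal homeomorphism. We raise the coordinates to a power of $p$ so that they
are defined on the fibers written here.)

The construction of $\cH$ as a GIT quotient provides an ample $\Gm$-linearized line
bundle $\cL$. Its value on a family $\cE$ is a determinant of cohomology
$\det R\Gamma(\cE\otimes u)$, where $u\in K(\fC)$ has Euler characteristic zero. In the
Grothendieck group of $C$, the class $F_*u-qu$ has rank zero and Euler
characteristic zero. So it lies in the finite group $\mathrm{Pic}^0(C)$. Replacing
$\cL$ by a power, we may assume that
\begin{equation}\label{eq:u}
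F_*u=qu\quad\text{in }K(C).
\end{equation}

Over $\C$, harmonic metrics give a homeomorphism $\cH(\C)\cong M(\C)\times\C$
\cite[\S4]{Si3}. We call a closed algebraic subset $\cS\subseteq\cH_{\ol K}$
\emph{special} if it is $\Gm$-stable and corresponds to $S(\C)\times\C$, where $S$ is
its fiber at $\lambda=1$. We also call $S$ special, and we write $\cS_0$ for the fiber at
$\lambda=0$. Finite unions and intersections of special subsets are special. So are
their irreducible components, since a homeomorphism of complex varieties respects
irreducible components.

The next proposition expresses the Lagrangian property of the Hitchin morphism.
For related results on cohomology support loci, see Arapura \cite{Ar}.

\begin{prop}\label{prop:hk}
Let $S$ be special of dimension $d$. Then the image and all the fibers of
$h_0|_{\cS_0}$ have dimension at most $d/2$.
\end{prop}

\begin{proof}
We work over $\C$ and may assume $S$ irreducible. The space $S^{\an}$ is Stein,
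being closed in the character variety. So $\cS_0$, which is homeomorphic to it, has
no rational cohomology in degrees $>d$ \cite{Na}. If a fiber of $h_0|_{\cS_0}$ has
dimension $m$, then $c_1(\cL)^m$ is non-zero on this projective variety. Hence
$2m\leq d$.

Let $\epsilon$ be the dimension of the image. We bound it by comparing two estimates of
a volume. The moduli space of Higgs bundles is stratified by polystable type. Each
stratum is hyperk\"ahler for the $L^2$-metric \cite{Hi}. Let $\omega$ and $\Omega$ be the
K\"ahler form and the holomorphic symplectic form for the Higgs complex structure.
Let $S^*$ be the smooth locus of the intersection of $\cS_0$ with the stratum
containing its generic point. It is a complex submanifold for both the Higgs and
the de Rham structures. So its tangent spaces are quaternionic, and on $S^*$ the
form $\omega^d$ is a constant multiple of $(\Omega\wedge\ol\Omega)^{d/2}$.

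Use the coordinates $\mathrm{tr}\,\theta^i$ on the Hitchin base, where $\theta$ is the Higgs
field. Let $B_R$ be the compact set of Higgs bundles with
$\|\mathrm{tr}\,\theta^i\|\leq R^i$ for $1\leq i\leq r$. Scaling $\theta$ by $R$ multiplies $\Omega$ by
$R$, so
\begin{equation}\label{eq:vol}
\vol(B_R\cap S^*)=R^d\,\vol(B_1\cap S^*).
\end{equation}

On each stratum, a positive multiple of $\omega$ is the curvature of the metric on $\cL$
given by the Quillen metric \cite{Qu} times $\exp(-c\|\theta\|^2_{L^2})$, for a suitable
constant $c$. This metric is continuous on the whole moduli space. Pull it back to
a resolution of $\cS_0$ or of a fiber of $h_0$. There its local potentials are bounded
and plurisubharmonic, so its Monge--Amp\`ere measure is locally finite and gives no
mass to proper analytic subsets \cite{BT}. Therefore $\vol(B_1\cap S^*)$ is finite.
Moreover, the integral of $\omega^{d-\epsilon}$ over a general fiber of $S^*\to h_0(\cS_0)$ is a
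fixed positive multiple of the $\cL$-degree of its closure. In particular it is
bounded below by a positive constant.

For $R\geq1$, Simpson's main estimate gives $\sup|\theta|\leq c_1R$ on $B_R$
(\cite[Lemma 2.7]{Si1}; see \cite[\S2.1]{Mo} for the linear dependence on $R$). So the
differential of $R^{-i}\,\mathrm{tr}\,\theta^i$ has norm at most $c_2R^{-1}$ on $B_R\cap S^*$. Let
$\eta_R$ be the pullback of a Euclidean K\"ahler form by $(R^{-i}\,\mathrm{tr}\,\theta^i)_i$. Then
$\omega\geq c_3R^2\eta_R$ on $B_R\cap S^*$. The image of $B_R\cap\cS_0$ under this map does not
depend on $R$. Integrating along the fibers, we get
\[
\vol(B_R\cap S^*)\geq c_4R^{2\epsilon}\int_{B_R\cap S^*}\omega^{d-\epsilon}\wedge\eta_R^\epsilon
\geq c_5R^{2\epsilon},
\]
with positive constants independent of $R$. By \eqref{eq:vol}, $2\epsilon\leq d$.
\end{proof}

Now we transfer these bounds to the $p$-adic side. We write $\wh M_\eta\subseteq M_K^{\an}$
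for the generic fiber of the $p$-adic completion of $M$, and use the same notation
after finite extensions of $K$.

\begin{prop}\label{prop:graded}
Let $S$ be special of dimension $d$, defined over a finite extension $K_1$ of $K$
with ring of integers $V_1$. Let $\ol S$ be its closure in $M_{V_1}$.
\begin{enumerate}
\item[{\rm(1)}] The image under $h$ of the special fiber of $\ol S$ has dimension at
most $d/2$.
\item[{\rm(2)}] Let $P$ be a $\Gm$-equivariant vector bundle on $\cH$ and let $j>d/2$.
Then every homogeneous class in $H^j(\cH,P)$ restricts to zero on
$S^{\an}\cap\wh M_\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\ol\cS\subseteq\cH_{V_1}$ be the reduced closure of $\Gm\cdot S$. It is flat over $V_1$,
the function $\lambda$ is not a zero divisor on it, and its fiber at $\lambda=1$ is $\ol S$.
Let $D$ be its scheme-theoretic fiber at $\lambda=0$. The generic fiber of $D$ is
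supported on $\cS_0$.

Cover $\ol\cS$ by finitely many $\Gm$-stable affine opens. Let $C_a$ and $D_a$ be the parts
of weight $a$ in the \v Cech complexes of $P$ on $\ol\cS$ and on $D$. Let $\wh C_a$ be the
$p$-adic completion of $C_a$. Since $(\lambda,h)$ is proper and has positive weights, the
reduction of $C_a$ to the residue field has finite dimensional cohomology, which
vanishes for $a\ll0$. So the cohomology of $\wh C_a$ is finitely generated over $V_1$,
and vanishes for $a\ll0$. Since $h_0$ is proper, the cohomology of $D_a$ is finitely
generated, so $D_a$ is derived $p$-complete. Hence we have exact triangles
\begin{equation}\label{eq:tri}
\wh C_{a-1}\xrightarrow{\ \lambda\ }\wh C_a\lra D_a .
\end{equation}

If $j>d/2$, then $H^j(D_a)\otimes K_1=0$ by the bound on fibers in Proposition
\ref{prop:hk}. By \eqref{eq:tri} and induction on $a$, we get
$H^j(\wh C_a)\otimes K_1=0$. The restriction of a class of weight $a$ to the completion of
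$\ol S$ factors through $H^j(\wh C_a)$. This proves (2).

For (1), take $P=\cL^b$ with $b$ so large that on the special fiber of $\ol\cS$ it is
globally generated and has no higher cohomology. Let $\Gamma=\bigoplus_a\Gamma_a$ be its
module of sections on that fiber. Then $H^0(\wh C_a)$ is free of rank $\dim\Gamma_a$. By
\eqref{eq:tri} and the bound on the image in Proposition \ref{prop:hk},
\[
\dim\Gamma_a\leq\sum_{a'\leq a}\dim H^0(D_{a'})\otimes K_1=O(a^{d/2}).
\]
So the support of the finitely generated graded module $\Gamma$ in $\A^1\times\A^\nu$ has
dimension at most $d/2+1$. This support contains the $\Gm$-orbit of the product of
$\{1\}$ with the image in (1), which proves (1).
\end{proof}

Next we bring in Frobenius. For $\fY=\fX$ or $\fC$, let $M(\fY)$ be Langer's moduli
space over $V$ of semistable torsion free sheaves with integrable connection having
the Hilbert polynomial of $\cO^{\oplus r}$ \cite{La1}. Thus $M(\fC)=M$. Let
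$\cT(\fY)\subseteq\wh{M(\fY)}_\eta$ be the tube of the locus of nilpotent $p$-curvature in
the special fiber. By Langton's theorem for connections \cite{La1}, its
$\ol K$-points are the semisimple isocrystals of rank $r$. We use the following
results of Abe and Yu.

\begin{thm}[{\cite[Theorems 6.2.1, 6.4.4 and \S\S7.1, 7.3]{AY}}]\label{thm:AY}
The tube $\cT(\fY)$ is open in $M(\fY)_K^{\an}$. It has an endomorphism $\Phi$ which
induces Frobenius pullback on families. The image of $\Phi$ lies in a compact subset
of $\cT(\fY)$. At a fixed point of $\Phi^n$, the tangent map of $\Phi^n$ does not have the
eigenvalue $1$.
\end{thm}

Let us match this with the formulation in \cite{AY}. There the tube is shown to be
the locus where the radius of convergence, a continuous function, exceeds
$p^{-1/(p-1)}$. The map $\Phi$ is defined where the radius exceeds
$\max(|\varpi|,p^{-1/(p-1)})$, which is the whole tube because $e\leq p-1$. It raises the
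radius to the power $1/q$, and the loci where the radius is at least a given number
larger than $p^{-1/(p-1)}$ are compact.

Let $K_1$ be a finite extension of $K$ with uniformizer $\pi_1$. For $N\geq2$ put
$K'=K_1(\pi)$ with $\pi^N=\pi_1$, and let $V'$ be its ring of integers. On each affine open
$U$ of $M$, choose lifts $\tilde h_i$ of the coordinates of $h$. Let $U_N$ be the spectrum
of the subring of $\cO(U)\otimes K'$ generated by $\cO(U)\otimes V'$ and the $\tilde h_i/\pi$. The
$U_N$ glue to a flat $V'$-scheme $M_N$. The generic fiber of its completion is the
closed tube
\[
\cT_N=\{\,|\tilde h_i|\leq|\pi|\text{ for all }i\,\}\subseteq\cT(\fC)_{K'} .
\]
Modulo $\pi$, the functions $\tilde h_i/\pi$ do not depend on the lifts. They define a
morphism $h'$ from the special fiber of $M_N$ to $\A^\nu$. This special fiber is closed in
$h^{-1}(0)\times\A^\nu$. So $h'$ is projective, and $\cL$ is ample on the special fiber.

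\begin{prop}\label{prop:pol}
For large $N$, the map $\Phi$ preserves $\cT_N$. After replacing $\cL$ by a power, it
satisfies {\rm(A), (B), (C)} on $\cT_N$.
\end{prop}

\begin{proof}
For large $N$, the image of $\Phi$ lies in a compact subset of
$\{|\tilde h_i|<|\pi|\text{ for all }i\}$. This set is open in the analytification of a variety,
so it has no boundary. This gives (A). By Theorem \ref{thm:AY}, the fixed subspace of
$\Phi^n$ has zero tangent spaces, which gives (C).

To prove (B), write $M$ as a GIT quotient of a parameter scheme $Q$ by a general linear
group $H$, with an equivariant universal connection $\cE$. Let $Q_N$ be the closure of the
generic fiber in $Q\times_MM_N$. Over the completion of $Q_N$ the connection $\cE$ is
topologically quasi-nilpotent. So it is a crystal, and $F^{n*}\cE$ is defined. Put
\[
\mathcal N_n=\det R\Gamma(F^{n*}\cE\otimes u)\otimes\cL^{-q^n}.
\]
This is an $H$-equivariant line bundle on the completion of $Q_N$. Its generic fiber is
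the pullback of $\Phi^{n*}L\otimes L^{-q^n}$. Modulo $\varpi$, the bundle $F^{n*}\cE$ is the usual
pullback by $F^n\times\mathrm{id}$. So the projection formula and \eqref{eq:u} give an
invariant trivialization of $\mathcal N_n$ modulo $\varpi$. We must descend a power of
$\mathcal N_n$ to $M_N$, with an exponent independent of $n$.

Let $\Spec A$ be the inverse image in $Q_N$ of $U_N$, for $U$ in a fixed finite affine
cover of $M$. By \cite[Theorem 1.1]{vdK}, each $H^i(H,A)$ is a finitely generated
$A^H$-module. It is $p$-power torsion for $i>0$. So $H^1(H,A)$ and $H^2(H,A)$ are killed by
some $p^t$. It follows that the $p$-adically completed complex of cochains has $H^0$ equal
to the completion of $A^H$, and $H^1$ killed by $p^t$.

Lift the trivialization to a generator $\xi$ of $\mathcal N_n$ over $\wh A$. The action of $H$
on $\xi$ is given by a multiplicative cocycle $\gamma\equiv1\bmod\varpi$. Since $e\leq p-1$, we have
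$\gamma^p\equiv1\bmod p\varpi$, so $\log\gamma^p$ is an integral additive cocycle. Write
$p^t\log\gamma^p=\partial y$ with $y\in\wh A$. Then $\exp(-p^2y)\,\xi^{p^{t+3}}$ is an invariant
generator of $\mathcal N_n^{p^{t+3}}$, which lifts the given trivialization. It descends to a
generator of $(\Phi^{n*}L\otimes L^{-q^n})^{p^{t+3}}$ on the generic fiber of $\wh U_N$.

On an overlap, which we again denote by $U$, two such generators differ by an element
of $1+\varpi\wh{A^H}$. The ring $A^H$ is finite over $\cO(U_N)$ and has the same generic fiber,
so a power of $p$ multiplies it into $\cO(U_N)$. Therefore a further $p$-power of the
transition functions, with exponent independent of $n$, lies in $1+\pi\wh{\cO(U_N)}$. This
proves (B) for a power of $\cL$.
\end{proof}

We now choose the curve. If $\dim X=1$, take $\fC=\fX$. Otherwise we require the
following of a smooth complete intersection curve $C\subseteq X$.
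\begin{enumerate}
\item[(i)] For $1\leq i\leq r$, restriction from $H^0(X,\mathrm{Sym}^iF_{\rm abs}^*\Omega^1_X)$ to
$H^0(C,\mathrm{Sym}^iF_{\rm abs}^*\Omega^1_C)$ is injective, where $F_{\rm abs}$ is the absolute
Frobenius.
\item[(ii)] Every semistable torsion free connection on $X_{\ol k}$ with the Hilbert
polynomial of $\cO^{\oplus r}$ is locally free at the generic point of $C_{\ol k}$.
\end{enumerate}
The spaces in (i) are finite dimensional. The sheaves in (ii) form a bounded family,
so each is locally free outside a hypersurface of a fixed degree. Hence both conditions
hold once $C$ passes through suitable finitely many points with suitable tangent
directions. By Bertini's theorem there is such a curve of high degree over a finite
extension of $k$. After the corresponding unramified extension of $V$, which does not
affect Theorem \ref{thm:1}, we lift it to a complete intersection $\fC\subseteq\fX$.

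By the Lefschetz theorem over $\C$, restriction is a closed immersion of character
varieties. So it identifies $M(\fX)_K$ with a closed subscheme of $M_K$, and it preserves
monodromy groups.

\begin{lem}\label{lem:clopen}
There is an open and closed subspace $\cZ_N$ of $M(\fX)^{\an}_{K'}\cap\cT_N$ whose
$\ol K$-points are the isocrystals on $X$ among the points of this space.
\end{lem}

\begin{proof}
Put $\cZ_N=\wh{M(\fX)}_\eta\cap\cT_N$, which is compact. A classical point of it is the class
of a connection having a lattice with semistable reduction. By (ii) this lattice
restricts to a lattice at the generic point of $C$. There the characteristic polynomial
of the $p$-curvature is independent of the lattice, and is unchanged by
semisimplification. So the $p$-curvature is nilpotent on $C$, and by (i) it is nilpotent
on $X$.

Thus $\cZ_N\setminus\cT(\fX)$ is a quasi-compact rigid open subspace with no classical point.
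It is therefore empty, and $\cZ_N=\cT(\fX)\cap\cT_N$. This is open by Theorem \ref{thm:AY}.
\end{proof}

The last preparation is a standard way to recognize a semisimple group from its
invariants. For a representation $R$ of $\GL_r$ and a connection $E$ of rank $r$, we
write $R(E)$ for the associated connection.

\begin{lem}\label{lem:group}
Let $G\subseteq\GL_r$ be semisimple.
\begin{enumerate}
\item[{\rm(1)}] There is a representation $R$ of $\GL_r$ such that $G$ is the pointwise
stabilizer of $R^G$, and $R^H\neq R^G$ for every proper reductive subgroup $H$ of $G$.
\item[{\rm(2)}] Put $c=\dim R^G$. Let $S\subseteq M(\fX)_{\ol K}$ be an irreducible closed subset
on which $\beta^0(R(-))\geq c$, and which has a point with monodromy group $G$. Then every
point of $S$ with $\beta^0(R(-))=c$ has monodromy group $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A representation with the first property exists by Chevalley's theorem, and this
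property persists when summands are added. Every representation of $G$ is a summand
of the restriction of one of $\GL_r$. So it is enough to find finitely many
representations of $G$ such that each $H$ has extra invariants in one of them. Let
$\mathfrak h\subseteq\mathfrak g$ be the Lie algebras. If $\mathfrak h=\mathfrak g$, use the regular
representation of $\pi_0(G)$. If $\mathfrak h$ is not $G$-stable, use $\End(\mathfrak g)$, which
contains an $H$-invariant projector onto $\mathfrak h$. Otherwise $\mathfrak h$ is one of finitely
many proper ideals, and $H$ has finite image in $\GL(\mathfrak g/\mathfrak h)$. By Jordan's theorem,
the irreducible representations of this finite group have bounded dimension. Use
$\End(U)$, where $U$ is an irreducible representation of larger dimension of the image of
$G$ in $\GL(\mathfrak g/\mathfrak h)$.

(2) For a reductive subgroup $H\subseteq\GL_r$, the semisimple representations of the
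topological fundamental group which are conjugate into $H$ form a closed subvariety $M_H$
of the character variety \cite{Vi}. There are countably many $H$ up to conjugacy. By
Baire's theorem, some point of $S(\C)$ lies only in those $M_H$ which contain $S(\C)$. Let
$H$ be its monodromy group. Then $S(\C)\subseteq M_H$, so we may assume $G\subseteq H$. Since
$\dim R^H\geq c$, we get $R^H=R^G$, and so $H=G$. Thus all points of $S$ have monodromy in $G$,
and we conclude by (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Take $R$ and $c$ as in Lemma \ref{lem:group}. Let $\Sigma\subseteq M(\fX)_{\ol K}$ be the set of
semisimple connections $E'$ with
\[
\beta^0(R(E'))\geq c,\qquad\beta^i(E')\geq\beta^i(E)\quad(0\leq i\leq2\dim X).
\]
Let $\Sigma'\subseteq\Sigma$ be the subset where one of these inequalities is strict. We claim
that both are special subsets of $M_{\ol K}$. By semicontinuity, the same conditions on
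polystable objects define $\Gm$-stable closed subsets of Simpson's moduli space of
$\lambda$-connections on $\bX_\C$. The dimensions of the cohomology groups of the
$\lambda$-connections attached to a harmonic bundle do not depend on $\lambda$ \cite[\S2]{Si1}. The
restriction of a harmonic bundle to $\fC_\C$ is harmonic. So the images of these subsets in
$\cH(\C)$ are constructible and correspond to the closed sets $\Sigma(\C)\times\C$ and
$\Sigma'(\C)\times\C$. This proves the claim.

Choose $K_1$ so that $E$, $\Sigma'$ and the irreducible components of $\Sigma$ are defined over
it. Choose $N$ so large that Proposition \ref{prop:pol} applies and $E$ is a point of $\cT_N$.
We may also assume the following for each irreducible component $S$ of $\Sigma$:
\begin{equation}\label{eq:cone}
\begin{gathered}
\text{the image under $h'$ of the special fiber of the closure}\\
\text{of $S$ in $M_N$ has dimension at most $\tfrac12\dim S$.}
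\end{gathered}
\end{equation}
Indeed, let $\mathfrak a$ be the ideal of polynomials in the $h_i$ which are zero on the special
fiber of $\ol S$. If an element of $\mathfrak a$ has leading form of degree $t<N$ at the origin,
then lifting it and dividing by $\pi^t$ shows that this leading form vanishes at $h'$. So for
large $N$ the image in \eqref{eq:cone} lies in the tangent cone at the origin of the zero
set of $\mathfrak a$. Its dimension is at most $\frac12\dim S$ by Proposition \ref{prop:graded}(1).

Replace $\cL$ by a power as in Proposition \ref{prop:pol}, which moreover has homogeneous
sections $f_0,\dots,f_s$ defining an immersion $\cH\to\PP^s_V$. Then the bundles $P_{a,j}$ come
from equivariant bundles on $\cH$, and the classes $v_{a,j}$ come from homogeneous classes
on $\cH$.

By Lemmas \ref{lem:frob} and \ref{lem:clopen}, the reduced closed subspace
$\cZ_N\cap\Sigma^{\an}$ of $\cT_N$ is stable under $\Phi$. It contains all the $F^{n*}E$, and none of
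them lies in $\Sigma'$. It has finitely many irreducible components, and $\Phi$ maps each of
them into one of them. Starting from a component through a point $F^{n*}E$, we therefore
reach a component $Z$ which contains another such point and satisfies $\Phi^l(Z)\subseteq Z$ for
some $l\geq1$.

The space $Z$ is an irreducible component of $S^{\an}\cap\cT_N$, for an irreducible component
$S$ of $\Sigma$. So it has pure dimension $d=\dim S$. Let $\fZ$ be its closure in the completion
of $M_N$. By \eqref{eq:cone} and Lemma \ref{lem:cd},
\[
j:=\cd(Z)\geq d/2 .
\]
The set $S'=S\cap\Sigma'$ is special, and it is a proper subset of $S$. So $j>\frac12\dim S'$. By
Proposition \ref{prop:graded}(2), all the $v_{a,j}$ vanish on $Y=Z\cap S'^{\an}$. Conditions (A),
(B), (C) pass from $\Phi$ on $\cT_N$ to $\Phi^l$ on its closed subspace $Z$. So Proposition
\ref{prop:fix} gives a periodic point of $Z$ outside $S'$.

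This point is a semisimple isocrystal $E'$ on $X$. The isocrystals $F^{n*}E'$ are semisimple
by Lemma \ref{lem:frob}, and so they are determined by their moduli points. Hence $E'$ is
periodic. It lies in $S\setminus\Sigma'$, so $\beta^i(E')=\beta^i(E)$ for all $i$, and its monodromy
group is $G$ by Lemma \ref{lem:group}(2).

Finally, suppose that $E$ is not periodic. By Lemma \ref{lem:frob}, $\Phi$ is injective on
$\cZ_N(\ol K)$. So the orbit of $E$ is infinite, and we can start the construction of $Z$ from
a component of positive dimension. By injectivity again, $d>0$, and so $j\geq1$. Then the
classes $v_{a,j}$ also vanish on the union of $Y$ with any finite set of classical points
outside $Y$. Applying Proposition \ref{prop:fix} to these unions, we obtain infinitely many
$E'$.
\end{proof}

To pass to $\ell$-adic sheaves we use the following consequence of known results. We fix
embeddings of $\ol\Q$ in $\ol K$ and in $\ol\Q_\ell$.

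\begin{lem}\label{lem:comp}
Let $k$ be finite, $\ell\neq p$, and let $G\subseteq\GL_r$ be semisimple. Let $\beta^i$ be integers.
There is a periodic isocrystal on $X$ with monodromy group $G$ and Betti numbers $\beta^i$ if
and only if, over a finite extension of $k$, there is a lisse $\ol\Q_\ell$-sheaf on $X$ with
geometric monodromy group $G$ and geometric Betti numbers $\beta^i$.
\end{lem}

\begin{proof}
Start from an object of either kind. After extending $k$ and changing the Frobenius
structure, we may assume that it is a direct sum of geometrically irreducible objects with
determinants of finite order. These are pure of weight zero and have companions of the
other kind \cite{Ab}, \cite{AE}, \cite{Ke}. On both sides $H^i$ is pure of weight $i$ (see
\cite{AC} for the $p$-adic side). So the equality of the $L$-functions gives the equality of
the Betti numbers.

The geometric monodromy groups do not change on restriction to a lifted complete
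intersection curve. They have finite index in the arithmetic monodromy groups (see
\cite{DA}), so on both sides they equal the arithmetic groups after a further extension of
$k$. By Drinfeld's theorem \cite{Dr2}, which includes the $p$-adic places in the case of a
curve, the arithmetic groups of companions agree as subgroups of $\GL_r$ over $\ol\Q$, up to
conjugacy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Since $e$ is prime to $p$ and $k$ is algebraically closed, $V=W(k)[p^{1/e}]$. Put
$V_0=\Z_p[p^{1/e}]$. By N\'eron desingularization, $V$ is a filtered colimit of connected smooth
$V_0$-algebras $A$. Let $V'$ be a finite extension of $V$ over which $E$ has a lattice. For
large $A$, we can descend $\fX$ to a projective smooth $A$-scheme $\fX_A$ with a section and
with geometrically connected fibers. We can descend $V'$ to a finite flat $A$-algebra $A'$,
and the lattice to an $A'$-flat coherent sheaf with integrable connection, whose
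$p$-curvature is nilpotent modulo $p^{1/e}$.

Take $R$ as in Lemma \ref{lem:group}(1), and descend a basis of the horizontal sections of
$R(E)$ as well. Consider the following conditions at a geometric point of $\Spec A'[1/p]$:
the connection is semisimple; its Betti numbers are the $\beta^i(E)$; the descended sections
form a basis of the horizontal sections; and their stabilizer is conjugate to a Galois
conjugate of $G$. These conditions are constructible, and they hold over $V'[1/p]$. So they
hold at all points once $A$ is large enough. By Lemma \ref{lem:group}(1), they imply that the
monodromy group is a Galois conjugate of $G$.

Let $x$ be a closed point of $\Spec A$ which is a specialization of the image of $\Spec k$.
Its residue field is finite. As $A$ is smooth over $V_0$, the point $x$ lifts to a point with
values in a finite unramified extension of $V_0$. By pullback we get a lift of the fiber $X_x$
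to a ring of ramification index $e$, and an isocrystal on $X_x$ satisfying the conditions above.

Apply Theorem \ref{thm:1}, and then Lemma \ref{lem:comp} with a suitable embedding of $\ol\Q$
in $\ol\Q_\ell$. We obtain a local system on the geometric fiber $X_{\ol x}$ with monodromy group
$G$ and Betti numbers $\beta^i(E)$. It extends to $\fX_A$ over the strict henselization of $A$ at
$\ol x$, and so gives a local system $\mathbb L$ on $X$. Its monodromy group is $G$, because the
specialization homomorphism $\pi_1^{\et}(X)\to\pi_1^{\et}(X_{\ol x})$ is surjective. Its Betti numbers
are the $\beta^i(E)$ by smooth and proper base change.
\end{proof}

\end{document}
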